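# The zero dispersion limit of the Camassa–Holm equation and long-time asymptotics for step-like data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the zero dispersion limit of the conservative Camassa–Holm flow for all times and for every initial profile that is uniformly locally in $H^1$. Nothing is assumed about its sign, shape or decay, and the profile is not modified. The weak limit is read off from a harmonic function in a half-plane that satisfies an explicit monotone boundary condition. The same function describes the oscillations: at each time, outside a countable set of positions, all their limits are reflectionless on their spectrum, and this spectrum evolves according to Whitham's equations.

As an application, we obtain the long-time behavior of step-like solutions with arbitrary finite energy perturbations, a problem raised by Chang, Eckhardt and Kostenko. In particular, the Laguerre infinite-peakon solutions converge to a rarefaction wave, uniformly on the line.

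## 1. Introduction

### 1.1. The Camassa–Holm equation on large scales

The equation
$$u_t-u_{xxt}+3uu_x=2u_xu_{xx}+uu_{xxx}\tag{1.1}$$
of Camassa and Holm [9] is an integrable shallow water model whose solitons are peaked and whose smooth solutions can break. To continue past breaking, one keeps track of an energy measure $\mu$ and works with *conservative solutions* [8, 22], which are weak solutions of
$$u_t+uu_x+P_x=0,\qquad \mu_t+(u\mu)_x=(u^3-2Pu)_x,\qquad P=\tfrac14e^{-|\cdot|}*(u^2+\mu).\tag{1.2}$$
With $\omega=u-u_{xx}$ and $\upsilon=\mu-(u^2+u_x^2)dx$, the associated spectral problem is
$$-f''+\tfrac14f=z\,\omega f+z^2\upsilon f.\tag{1.3}$$

For integrable momentum $\omega$ the spectrum is discrete and solutions split into peakons [17]. Eckhardt and Kostenko [16] constructed the flow for rough data that do not decay at $+\infty$, where every spectral type occurs. Chang, Eckhardt and Kostenko [10] then used the moment problem to follow each individual peakon of such a solution, for discrete spectral measures and for Laguerre and Jacobi weights. They asked for the long-time behavior when one only knows that $u_0-c\in H^1[0,\infty)$; see [10, Sections 1.2 and 6.3]. This class allows embedded singular spectrum and infinitely many eigenvalues. It therefore lies outside the scope of the Riemann–Hilbert analysis in [5, 28, 33], which needs regular scattering data.

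The question concerns the scale on which $x$ and $t$ are comparable. The function $u^\varepsilon(\xi,\tau)=u(\xi/\varepsilon,\tau/\varepsilon)$ solves
$$u_\tau+3uu_\xi=\varepsilon^2\,(u_{\xi\xi\tau}+2u_\xi u_{\xi\xi}+uu_{\xi\xi\xi}),\tag{1.4}$$
and its initial values tend to a step as $\varepsilon\to0$. So we face a special case of the *zero dispersion problem*: describe the solution of (1.4) with a given initial profile $v$ as $\varepsilon\to0$. (A linear term $2\kappa u_\xi$ in (1.4) is absorbed by adding $\kappa$ to $u$ and passing to a moving frame.)

Once the solution of the Hopf equation $u_\tau+3uu_\xi=0$ has broken, one expects oscillations of wavelength $\varepsilon$. They should look locally like finite-gap waves whose spectra obey Whitham's modulation equations [18, 21]. For the Korteweg–de Vries equation this picture rests on the work of Lax and Levermore [27], Venakides [32], and Deift, Venakides and Zhou [11]. These papers treat profiles of special shape, such as a single well, and rely on WKB approximations of the scattering data. For the Benjamin–Ono equation, Gérard [19] found the weak limit for general data from an explicit solution formula. For (1.4), the modulation equations were derived by Abenda and Grava [1] and tested numerically in [2]. We know of no previous proof that the limit exists after the breaking time.

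### 1.2. Overview of the main results

Our main result is Theorem 6.1. Given $v$, define for real $\lambda$ the plane curve
$$\Gamma_\lambda(\eta)=\left(\frac12\int_0^\eta\sqrt{(1-4\lambda v)^+}\,d\eta',\ \int_0^\eta\frac{|v|\,\mathbb 1_{\{4\lambda v>1\}}}{\sqrt{4\lambda v-1}}\,d\eta'\right),\qquad\eta\in\mathbb R.\tag{1.5}$$
It is a staircase, horizontal where (1.3) is classically forbidden and vertical where it is classically allowed. For each $(\xi,\tau)$ there is a unique harmonic function $g$ of $z=\lambda+iy$, $y>0$, which obeys a natural growth bound and satisfies
$$(g,\partial_yg)(\lambda+i0)\in\Gamma_\lambda(\mathbb R),\qquad g=\frac\xi2-\operatorname{Re}\Big(\frac{\tau}{4z}+A_1(\xi,\tau)z+O(z^2)\Big)\quad(z\to0).$$
We prove that $u^\varepsilon$ converges weakly to $\partial_\xi A_1$ for all times. Roughly speaking, the local spectrum of the oscillations consists of those $\lambda$ for which the Cauchy data of $g$ lie on a vertical step, and the oscillations are reflectionless there. A staircase with a single step corresponds to the two-sided constraint of Lax and Levermore.

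Section 2 sets up space-time transfer matrices for weak solutions, using Lagrangian coordinates constructed in Appendix A. The logarithm of the norm of such a matrix is subharmonic in $z$. On the large scale, this says that $|g(\,\cdot\,;\xi,\tau)-g(\,\cdot\,;\xi',\tau')|$ is subharmonic *across the real axis*. Section 3 studies harmonic functions with this property. In Section 4 we show that it determines $g$ from the initial data, for any bounded sequence of solutions (Theorem 4.1). Section 5 passes from $g$ back to the microscopic scale, and Section 6 contains the main theorem.

Section 7 returns to the question from [10]. Every solution whose initial data have Lyapunov exponents at $\pm\infty$ has a self-similar weak limit (Corollary 7.1). For steps of finite energy, the solution approaches a set of finite-gap profiles along every ray. For increasing steps it converges uniformly to a rarefaction wave away from the soliton rays (Theorem 7.2).

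We obtain neither rates of convergence nor the phases of the oscillations. For general $v$ we do not claim that the number of gaps is finite.

Several ideas have antecedents. The comparison with a one-parameter family in Theorem 4.1 is modeled on Kruzhkov's entropies [26], and the last step of the uniqueness proof is Carleman's method, as in [4]. The function $\eta(\lambda)$ of Section 4 corresponds to the characteristics of generalized hydrodynamics [12]; see [3] for a hydrodynamic limit of the Toda lattice. The use of a constant non-real boundary condition in Section 5 comes from Breimesser and Pearson [6] and Remling [29], who treat spatial shifts. Extensions of their results to time evolutions are discussed in [25, 30]. Localization by rapidly decreasing polynomials is familiar from weighted approximation [31].

### Notation

We write $\mathbb C_\pm$ for the open half-planes and $f^\pm$ for positive and negative parts. A *half-disk at* $\lambda\in\mathbb R$ is a set $\{z\in\mathbb C_+:|z-\lambda|<\rho\}$. Real-valued functions on $\mathbb C_+$ are always extended by $f(\bar z)=f(z)$. The *slope* of a vector $Y\in\mathbb C^2$ is $Y_2/Y_1$. For $c\in\mathbb R$ we set
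$$E_c=\{\lambda\in\mathbb R:4c\lambda\ge1\},\qquad\gamma_c(z)=\tfrac12\operatorname{Re}\sqrt{1-4cz}.$$

## 2. Preliminaries

**Definition 2.1.** The set $\mathcal B_K$ consists of all pairs $(u,\mu)$ of a real function $u\in H^1_{\rm loc}(\mathbb R)$ and a Borel measure $\mu\ge(u^2+u'^2)dx$ with $\mu((x,x+1))\le K$ for all $x$. It is compact under locally uniform convergence of $u$ and vague convergence of $\mu$. A *conservative solution* is a continuous curve of such pairs, defined for all $t\in\mathbb R$, which stays in some $\mathcal B_K$ on each bounded time interval and satisfies (1.2) in distributions.

This covers the global solutions constructed for finite energy data [8, 22], for periodic data [23], for data with constant asymptotics [20], and on the phase space of [10, 16]. Our results hold for every conservative solution, so no uniqueness theorem is needed.

For $z\neq0$ and $Y=(f,\,f'/z-u'f)^\top$, equation (1.3) becomes
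$$dY=\begin{pmatrix}z\,du&z\,dx\\ (\frac1{4z}-u)\,dx-z\,(d\mu-u^2dx)&-z\,du\end{pmatrix}Y,\tag{2.1}$$
whose solutions we take left-continuous. In the parameter $x+\mu([0,x))$ the coefficients are bounded. It follows that transfer matrices converge, locally uniformly in $z$, if the pairs converge in $\mathcal B_K$ and the endpoints are not atoms of the limit. A solution with slope $M$ satisfies
$$d\log Y_1=z\,du+zM\,dx.\tag{2.2}$$
One also has the Lagrange identity
$$d\operatorname{Im}(Y_2\overline{Y_1})=-\frac{\operatorname{Im}z}{|z|^2}\Big(\big(\tfrac14|f|^2+|f'|^2\big)dx+|zf|^2d\upsilon\Big).\tag{2.3}$$
For $z\in\mathbb C_+$, transport to the left thus preserves slopes in $\overline{\mathbb C_+}\cup\{\infty\}$.

For non-real $z$ there is, up to a factor, exactly one solution with $f\in H^1$ near $\pm\infty$; see [14]. We denote its slope by $M_\pm(z;x)$. By (2.3), the functions $\pm M_\pm$ and
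$$G=\frac1{M_--M_+}$$
are Herglotz functions. The quotient $G/z$ is the diagonal of the Green's function of (1.3).

**Lemma 2.2.** *There is $r=r(K)>0$ such that, for pairs in $\mathcal B_K$, the functions $zM_\pm$ are analytic, uniformly bounded and different from each other in $|z|<r$. Moreover,*
$$\pm M_\pm=-\frac1{2z}+u+a_\pm z+O(z^2),\qquad G=z+2uz^2+(4P+2u^2)z^3+O(z^4),\tag{2.4}$$
*where $d(a_\pm+u^2)=\pm(a_\pm dx-d\mu)$. For $z$ in a compact subset of $\mathbb C_+$, the values $\pm M_\pm$ stay in a compact subset of $\mathbb C_+$, and $G(z;x)$ depends continuously on the pair.*

*Proof.* For $|z|<r(K)$ the form of (1.3) is uniformly coercive on $H^1$ of the line and of every half-line. The Lax–Milgram theorem gives analyticity and the bounds, and $zM_\pm=\mp\frac12$ at $z=0$. Now insert the Laurent series into the Riccati equation
$$dM=\big(\tfrac1{4z}-u-2zu'M-zM^2\big)dx-z\,(d\mu-u^2dx).$$
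Each coefficient satisfies a linear equation with exactly one bounded solution. This gives the first expansion, the equation for $a_\pm$, and $a_++a_-=4P-2u^2$. The second expansion follows.

The functions $\pm M_\pm$ therefore form a normal family without constant limits, which proves the compactness claim. For small $z$, Green's functions depend weakly continuously in $H^1$ on the pair, by coercivity. Vitali's theorem extends the continuity of $G$ to $\mathbb C_+$. ∎

**Definition 2.3.** The *spectrum* of a pair is the smallest closed set that carries the measures of all the Herglotz functions $G(\,\cdot\,;x)$. The pair is *reflectionless* on $S\subseteq\mathbb R$ if, for every $x$, one has $\operatorname{Re}G(\lambda+i0;x)=0$ for almost all $\lambda\in S$.

**Example 2.4.** A pair that is reflectionless on $E_c$ and has no spectrum outside $E_c$ is the constant pair $(c,c^2dx)$. Indeed, $G$ increases on the interval $\mathbb R\setminus E_c$ and vanishes at zero, so its argument is known almost everywhere on $\mathbb R$. The exponential Herglotz representation gives $G=z/\sqrt{1-4cz}$. Then (2.4) yields $u=c$ and $P=c^2$.

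From now on, $a$ and $b$ denote points of the $(x,t)$-plane, and $o=(0,0)$.

**Proposition 2.5.** *A conservative solution with initial data in $\mathcal B_{K_0}$ stays in a set $\mathcal B_K$ with $K=K(K_0)$. There are matrices $T(z;b,a)$ of determinant one, analytic in $z\ne0$ and real for real $z$, with $T(z;b',b)T(z;b,a)=T(z;b',a)$ and the following properties. All constants depend only on $K_0$.*

*(i) For $z\in\mathbb C_+$ and for $0<|z|<r$ there are numbers $\psi_\pm(z;a)\neq0$ with*
$$T(z;a,o)\,(1,M_\pm(z;o))^\top=\psi_\pm(z;a)\,(1,M_\pm(z;a))^\top.$$

*(ii) If $a=(x,t)$ and $b=(x',t)$, then $T$ is the transfer matrix of (2.1), and*
$$\log\|T(z;b,a)\|\le C(|z|+|z|^{-1})(|x'-x|+1).$$

*(iii) Given $a=(x,t)$ and $t'$, there is $b=(x',t')$ with $|x'-x|\le C|t'-t|$ and*
$$\log\|T(z;b,a)\|\le C(1+|z|^{-2})|t'-t|+C|z|,\tag{2.5}$$
$$\log\frac{\psi_-(z;b)}{\psi_-(z;a)}=\frac{x'-x}2-\frac{t'-t}{4z}+O(|z||t'-t|),\qquad|z|<r.\tag{2.6}$$

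*Proof.* Let $X,U,H$ be the Lagrangian variables of Lemma A.1, evaluate $P$ at $X$, and put $h=H_s-U^2X_s$. In the label $s$, system (2.1) reads $Y_s=\mathcal AY$, where
$$\mathcal A=\begin{pmatrix}zU_s&zX_s\\(\frac1{4z}-U)X_s-zh&-zU_s\end{pmatrix}.\qquad\text{Set}\quad\mathcal W=\begin{pmatrix}0&-\frac12\\-\frac1{8z^2}+\frac U{2z}+P-U^2&0\end{pmatrix};$$
compare [13]. Differentiating (A.1) with respect to $s$ gives
$$X_{st}=U_s,\qquad U_{st}=(U^2-P)X_s+\tfrac12h,\qquad h_t=2(U^2-P)U_s.$$
Together with $U_t=-P_x$, these identities give $\mathcal A_t=\mathcal W_s+[\mathcal W,\mathcal A]$, entry by entry.

Let $\Phi_t=\mathcal W\Phi$ with $\Phi(s,0)=I$. The matrix $\Phi_s+\Phi\mathcal A(s,0)-\mathcal A\Phi$ solves the same linear equation in $t$ with zero initial value, so it vanishes. Hence the systems $Y_s=\mathcal AY$ and $Y_t=\mathcal WY$ are compatible. We let $T$ be their joint transfer matrix, representing $(x,t)$ by the smallest $s$ with $X(s,t)=x$.

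For fixed $t$, the matrix $\Phi$ is bounded in $s$. For small $z$, by (2.2) and (2.4), the solution with slope $M_\pm$ is the only one that is bounded near $\pm\infty$. So $T$ preserves these slopes for small $z$, and by analyticity on $\mathbb C_+$.

Consequently, $G(z;a)$ is the product of the first components of the vectors $T(z;a,o)(1,M_\pm(z;o))^\top$, divided by $M_-(z;o)-M_+(z;o)$. It is therefore analytic in $|z|<r_0=r(K_0)$ at all times. If $\sigma$ is its measure, then (2.4) gives
$$4P+2u^2=\int\lambda^{-4}d\sigma\le r_0^{-2}\int\lambda^{-2}d\sigma\le r_0^{-2}G'(0)=r_0^{-2}.$$
This proves the uniform bound, and (i) follows.

Gronwall's inequality gives (ii). For (iii), keep $s$ fixed and use Gronwall's inequality for $Y_t=\mathcal WY$; the term $C|z|$ accounts for crossing part of an atom at time $t'$. Finally, for almost all times,
$$\partial_t\log\psi_-=-\tfrac12M_-=-\tfrac1{4z}+\tfrac12X_t+O(z),$$
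which gives (2.6). ∎

Put $\ell=\log|\psi_-|$. In the uniformly well-conditioned bases $(1,M_\pm)^\top$, the matrix $T(z;b,a)$ is diagonal with entries $\psi_\pm(b)/\psi_\pm(a)$. Hence, locally uniformly in $z\in\mathbb C_+$,
$$\log|\psi_+|=-\ell+O(1),\qquad\log\|T(z;b,a)\|=|\ell(z;b)-\ell(z;a)|+O(1).\tag{2.7}$$
For $x>x'$, equations (2.2) and (2.3) now give
$$\ell(z;x,t)-\ell(z;x',t)=\frac12\operatorname{Re}\int_{x'}^x\frac{z\,dx}{G}+O(1),\qquad \ell(z;x,t)-\ell(z;x',t)\ge-O(1).\tag{2.8}$$

## 3. Harmonic functions with subharmonic modulus

Let $\mathcal H$ be the class of real harmonic functions $f$ on $\mathbb C_+$ such that $|f|$ extends subharmonically to $\mathbb C\setminus\{0\}$. A *nodal domain* of $f$ is a component of $\{z\in\mathbb C_+:f(z)\neq0\}$.

**Lemma 3.1.** *If $f\in\mathcal H$ and $D$ is a union of nodal domains, then $q=|f|\mathbb 1_D$ extends subharmonically to $\mathbb C\setminus\{0\}$. In particular, so do $f^+$ and $f^-$.*

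*Proof.* The non-negative subharmonic function $|f|$ lies in $H^1_{\rm loc}(\mathbb C\setminus\{0\})$. In $\mathbb C_+$ the function $q$ is locally Lipschitz with $\nabla q=\mathbb 1_D\nabla|f|$, so its even extension lies in $H^1_{\rm loc}(\mathbb C\setminus\{0\})$ too. For a test function $\varphi\ge0$,
$$0\ge\int\nabla|f|\cdot\nabla\big(\varphi\min(q/\delta,1)\big)\ge\int\min(q/\delta,1)\,\nabla q\cdot\nabla\varphi.$$
Letting $\delta\downarrow0$ gives $\Delta q\ge0$. ∎

Every point is a Lebesgue point of a locally bounded subharmonic function. So $f=f^+-f^-$ has a Lebesgue value at every real $\lambda\neq0$, which we denote by $f(\lambda)$. These values respect sums, moduli and inequalities.

Let $O_\pm(f)$ be the set of real $\lambda\ne0$ such that $\pm f>0$ in some half-disk at $\lambda$. The remaining points of $\mathbb R\setminus\{0\}$ are called *exceptional* for $f$.

**Lemma 3.2.** *Let $f\in\mathcal H$ be non-zero. Suppose that $f+\tau\operatorname{Re}\frac1{4z}$ is harmonic near zero for some $\tau\in\mathbb R$. Suppose also that $|f|\le\gamma\le C|z|$ for $|z|\ge1$, where $\gamma$ is positive and harmonic on $\mathbb C_+$. Then:*

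*(i) There is at most one nodal domain $D$ for which $f\mathbb 1_D$ is bounded near zero.*

*(ii) If an arc in a nodal domain joins two points of the same open half-axis, then $f$ has no zeros in the region between the arc and the axis.*

*(iii) Each open half-axis contains at most two exceptional points.*

*Proof.* (i) Suppose that there are two such domains. The corresponding functions $q_1,q_2$ from Lemma 3.1 are then subharmonic in all of $\mathbb C$.

Both $\gamma$ and $f+\tau\operatorname{Re}\frac1{4z}+\gamma+C'$ are positive and harmonic in $\mathbb C_+$ if $C'$ is large. The Herglotz representation thus gives $f=k\operatorname{Im}z+o(|z|)$ at infinity, uniformly in closed subsectors of $\mathbb C_+$. If $k\ne0$, a single nodal domain contains the distant part of every such sector. In either case, one of our two functions, say $q_2$, is $o(|z|)$ along every non-real ray. By dominated convergence its circular means are $o(R)$, and by subharmonicity so is its maximum on $|z|=R$. Let $I_j(R)=\int_{|z|<R}|\nabla q_j|^2$. Caccioppoli's inequality now gives
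$$I_1(R)I_2(R)=o(R^4).$$

Let $\theta_j(R)$ be the angular measure of $\{q_j>0\}$ on $|z|=R$. For large $R$ both are positive, and $\theta_1+\theta_2\le2\pi$. Subharmonicity and Wirtinger's inequality give, for almost all large $R$,
$$I_j\le\int_{|z|=R}q_j\,\partial_Rq_j\le\frac{R\theta_j}{2\pi}I_j'.$$
Hence $(\log I_1I_2)'\ge4/R$, a contradiction.

(ii) A second nodal domain meeting the region would be contained in it. Lemma 3.1 would then produce a non-zero subharmonic function with compact support. So $f$ does not change sign in the region and therefore has no zeros there.

(iii) If $\tau\ne0$, then near zero $f$ is the real part of a function with a simple pole, so it is unbounded there on exactly two nodal domains. By (i), there are at most three nodal domains in all cases.

Call $\lambda$ *accessible from* $D$ if a segment $(\lambda,\lambda+i\delta]$ lies in $D$. Every interval in $\mathbb R\setminus\{0\}$ contains an accessible point. This is clear if $f$ has a non-zero vertical limit somewhere on the interval. Otherwise the locally bounded function $f$ continues across it by odd reflection, and $\partial_yf$ cannot vanish identically there.

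By (ii), the convex hull of the points of a half-axis that are accessible from a fixed $D$ has no exceptional point in its interior. At most three such intervals cover a dense subset of the half-axis, which proves the claim. ∎

## 4. The macroscopic limit

In this section and the next, $\varepsilon_n\to0$ are positive numbers and $(u_n,\mu_n)$ are conservative solutions with initial data in one set $\mathcal B_{K_0}$. Our only assumption is that the limits
$$g_\eta(z)=\lim_{n\to\infty}\frac{\varepsilon_n}2\operatorname{Re}\int_0^{\eta/\varepsilon_n}\frac{z\,dx}{G_n(z;x,0)},\qquad z\in\mathbb C_+,\ \eta\in\mathbb R,\tag{4.1}$$
exist. This can always be achieved by passing to a subsequence.

**Theorem 4.1.** *For every $(\xi,\tau)\in\mathbb R^2$ there is exactly one harmonic function $g=g(\,\cdot\,;\xi,\tau)$ on $\mathbb C_+$ with the following properties.*

- *(P1) The function $g+\tau\operatorname{Re}\frac1{4z}$ is harmonic near zero, with value $\xi/2$ at zero.*
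- *(P2) One has $g-g_\eta\in\mathcal H$ for all $\eta\in\mathbb R$.*
- *(P3) For every $\delta>0$ there is $L$ such that $g_{-L}\le g\le g_L$ for $|z|\ge\delta$.*

*The functions $\varepsilon_n\ell_n(z;\xi/\varepsilon_n,\tau/\varepsilon_n)$ converge to $g$ locally uniformly on $\mathbb C_+\times\mathbb R^2$. Define real numbers $A_j(\xi,\tau)$ by*
$$g=\frac\xi2-\operatorname{Re}\Big(\frac\tau{4z}+A_1z+A_2z^2+O(z^3)\Big).\tag{4.2}$$
*Then, for all $\tau$ and $\xi'<\xi$, with $I_n=[\xi'/\varepsilon_n,\xi/\varepsilon_n)$,*
$$\varepsilon_n\int_{I_n}u_n(x,\tau/\varepsilon_n)\,dx\to A_1(\,\cdot\,,\tau)\Big|_{\xi'}^{\xi},\qquad\varepsilon_n\,\mu_n(I_n,\tau/\varepsilon_n)\to A_2(\,\cdot\,,\tau)\Big|_{\xi'}^{\xi}.\tag{4.3}$$

We first collect the properties of subsequential limits.

**Lemma 4.2.** *Every subsequence has a further subsequence along which $\varepsilon_n\ell_n(z;\xi/\varepsilon_n,\tau/\varepsilon_n)$ converges locally uniformly. Let $g$ be the limit and $f=g(\,\cdot\,;\xi,\tau)-g(\,\cdot\,;\xi',\tau')$. Then:*

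*(i) One has $f\in\mathcal H$ and $|f|\le C(|z|+|z|^{-2})(|\xi-\xi'|+|\tau-\tau'|)$.*

*(ii) Property (P1) holds, and (4.3) holds along the subsequence.*

*(iii) If $\tau=\tau'$ and $\xi>\xi'$, then $f>0$ on $\mathbb C_+$.*

*(iv) For every $\delta>0$ there is $C_\delta$ such that $f\ge0$ on $|z|\ge\delta$ whenever $\xi-\xi'\ge C_\delta|\tau-\tau'|$.*

*Proof.* Compactness and the bound in (i) follow from Proposition 2.5 and (2.7). Suppose that $\varepsilon_na_n\to(\xi,\tau)$ and $\varepsilon_nb_n\to(\xi',\tau')$. The functions $\varepsilon_n\log\|T_n(z;a_n,b_n)\|$ are non-negative, subharmonic and locally uniformly bounded on $\mathbb C\setminus\{0\}$. By (2.7), they converge to $|f|$ off the real axis, so
$$\varepsilon_n\log\|T_n(\,\cdot\,;a_n,b_n)\|\to|f|\quad\text{in }L^1_{\rm loc}(\mathbb C\setminus\{0\}).\tag{4.4}$$
This proves (i).

Lemma 2.2 gives $\int_{x'}^xa_-\,dx=\mu([x',x))+O(1)$. So (2.2) yields, for $|z|<r$,
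$$\log\frac{\psi_-(z;x,t)}{\psi_-(z;x',t)}=\frac{x-x'}2-z\int_{x'}^xu\,dx-z^2\mu([x',x))+O(|z|)+O(|z|^3|x-x'|).$$
Together with (2.6), this shows that the functions $\varepsilon_n\log\psi_{-,n}+\frac\tau{4z}$ are analytic and uniformly bounded in $|z|<r$. They are real on the real axis and equal $\xi/2$ at zero. Their Taylor coefficients thus converge, which proves (ii).

In (iii), we have $f\ge0$ by (2.8), and the last expansion gives $f\ge(\xi-\xi')/4$ in a fixed neighborhood of zero. The minimum principle gives $f>0$.

In (iv) we may take $\delta$ small. The lower bound just obtained and (i) show that $f\ge0$ on $|z|=\delta$ if $C_\delta$ is large. By Proposition 2.5 (iii), there is $\xi''$ with $|\xi''-\xi|\le C|\tau-\tau'|$ such that $g(\,\cdot\,;\xi,\tau)-g(\,\cdot\,;\xi'',\tau')$ is bounded on $|z|\ge\delta$. For large $C_\delta$ we have $\xi''\ge\xi'$, so $f^-$ is bounded on $|z|\geq\delta$ by (iii). It is subharmonic and vanishes on the boundary circle. Hence it vanishes on $|z|\ge\delta$. ∎

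*Proof of Theorem 4.1.* By (2.8), every limit in Lemma 4.2 satisfies $g(\,\cdot\,;\eta,0)=g_\eta$, and so it has properties (P1)–(P3). Only uniqueness remains to be shown.

Let $g$ and $\tilde g$ be two solutions and $w=g-\tilde g$. We claim that $w\in\mathcal H$. For every $z\neq0$, real or not, the map $\eta\mapsto g_\eta(z)$ is continuous by Lemma 4.2 (i). Its range contains $g(z)$ and $\tilde g(z)$ by (P3). Therefore
$$|w|=\min_\eta\big(|g-g_\eta|+|\tilde g-g_\eta|\big),$$
and $|w|$ is upper semicontinuous on $\mathbb C\setminus\{0\}$.

Let $Z$ be the set of points that are exceptional for $g-g_\eta$ or $\tilde g-g_\eta$ with some rational $\eta\ne\xi$. Lemma 3.2 applies to these functions with $\gamma=g_L-g_{-L}$, so $Z$ is countable. Let $\lambda\notin Z$ be real and non-zero with, say, $w(\lambda)>0$. Choose a rational $\eta\neq\xi$ with
$$\tilde g(\lambda)<g_\eta(\lambda)<g(\lambda).$$
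Since $\lambda\notin Z$, these inequalities hold throughout a half-disk at $\lambda$. Thus $|w|=|g-g_\eta|+|\tilde g-g_\eta|$ is subharmonic near $\lambda$.

The local submean inequality for $|w|$ is clear at non-real points and at zeros of $w$. So it holds at every point outside $Z$. Choose a subharmonic function $h\not\equiv-\infty$ that equals $-\infty$ on $Z$. Then $|w|+\delta h$ is subharmonic for every $\delta>0$, and letting $\delta\downarrow0$ proves the claim.

Now $w$ is harmonic near zero, and $|w|\le g_L-g_{-L}$ for $|z|\ge1$. By Lemma 3.2 (i), it does not change sign. Since $w(0)=0$, it vanishes identically. ∎

Fix $(\xi,\tau)$. For $z\in\mathbb C_+$ there is a unique number $\eta(z)$ with
$$g(z)=g_{\eta(z)}(z).$$
For real $\lambda\neq0$ we define the compact interval
$$J(\lambda)=\Big[\liminf_{z\to\lambda}\eta(z),\ \limsup_{z\to\lambda}\eta(z)\Big].\tag{4.5}$$
If a rational $\eta$ lies in the interior of $J(\lambda)$, then $\lambda$ is exceptional for $g-g_\eta$. So, outside a countable set, $J(\lambda)$ consists of a single point, which we call $\eta(\lambda)$. One should think of it as the starting point of the wave with spectral parameter $\lambda$ that arrives at $(\xi,\tau)$.

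For slowly varying data, (P2) is a boundary condition.

**Proposition 4.3.** *Suppose that $g_\eta=\int_0^\eta\gamma_{v(\eta')}\,d\eta'$ for some $v\in L^\infty(\mathbb R)$. Then (P2) may be replaced in Theorem 4.1 by:*

- *(P2′) As $y\downarrow0$, the pair $(g,\partial_yg)(\lambda+iy)$ converges in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$, and for almost all $\lambda$ the limit lies on the curve (1.5).*

*For the solution, this limit exists almost everywhere and equals $\Gamma_\lambda(\eta(\lambda))$.*

*Proof.* Since $\partial_y\gamma_c=\operatorname{Im}\big(c/\sqrt{1-4cz}\big)$, the function $\partial_yg_\eta$ is the Poisson integral of the second component of $\Gamma_\lambda(\eta)$. So $(g_\eta,\partial_yg_\eta)\to\Gamma_\lambda(\eta)$ almost everywhere and in $L^1_{\rm loc}$. For almost every $\lambda$, both components of $\Gamma_\lambda$ are finite, continuous and non-decreasing in $\eta$.

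Let $g$ satisfy (P1)–(P3). Away from zero, $g-g_{-L}$ and $g_L-g$ are subharmonic. The Riesz measure of the former is thus dominated by that of $g_L-g_{-L}$, which is absolutely continuous on $\mathbb R$. This gives the existence of the limits, both almost everywhere and in $L^1_{\rm loc}$.

Let $\eta_-<\eta(\lambda)<\eta_+$ be rational. Near $\lambda$, the functions $g-g_{\eta_-}$ and $g_{\eta_+}-g$ are non-negative, even and subharmonic, with Riesz measures on $\mathbb R$. Their boundary values and normal derivatives are therefore non-negative. So the Cauchy data of $g$ lie componentwise between $\Gamma_\lambda(\eta_-)$ and $\Gamma_\lambda(\eta_+)$. Now let $\eta_\pm\to\eta(\lambda)$.

Conversely, let $g$ be harmonic on $\mathbb C_+$, locally bounded on $\mathbb C\setminus\{0\}$, and satisfy (P2′). For $f=g-g_\eta$, monotonicity of $\Gamma_\lambda$ gives $f\,\partial_yf\ge0$ almost everywhere on $\mathbb R$. Let $\varphi\ge0$ be an even test function on $\mathbb C\setminus\{0\}$. Green's formula on $\{y>y_0\}$ gives, as $y_0\downarrow0$,
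$$\int_{\mathbb C_+}\sqrt{f^2+\delta}\,\Delta\varphi\ \ge\ \int_{\mathbb R}\varphi\,\frac{f\,\partial_yf}{\sqrt{f^2+\delta}}\,d\lambda\ \ge\ 0.$$
Letting $\delta\downarrow0$ yields (P2). ∎

## 5. Limit profiles

A *limit profile at* $(\xi,\tau)$ is a limit point of the translates
$$\big(u_n(\,\cdot+x_n,t_n),\ \mu_n(\,\cdot+x_n,t_n)\big),\qquad\text{where }\varepsilon_n(x_n,t_n)\to(\xi,\tau).$$
If $t_n=0$ for all $n$, we speak of an *initial limit profile at* $\xi$. The next result shows that the behavior of a limit profile near the spectral parameter $\lambda$ is decided by the initial data near $J(\lambda)$.

**Proposition 5.1.** *Let $g=g(\,\cdot\,;\xi,\tau)$, and suppose that $g_{\eta_-}<g<g_{\eta_+}$ in a half-disk at $\lambda_0\neq0$. Put $b_n^\pm=(\lfloor\eta_\pm/\varepsilon_n\rfloor,0)$.*

*(i) Suppose that every initial limit profile at a point of $[\eta_-,\eta_+]$ is a constant pair $(c,c^2dx)$ with $4c\lambda_0<1$. Then $\lambda_0$ is not in the spectrum of any limit profile at $(\xi,\tau)$.*

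*(ii) Suppose that $g_{\eta_+}-g_{\eta_-}\le C\operatorname{Im}z$ in the half-disk. Suppose also that there are Herglotz functions $\zeta_n$ such that, for almost all $\lambda$ near $\lambda_0$, the image of the slope $\zeta_n(\lambda+i0)$ under $T_n(\lambda;b_n^-,b_n^+)$ converges to a point $\zeta(\lambda)\in\mathbb C_+$. Then every limit profile at $(\xi,\tau)$ is reflectionless near $\lambda_0$. The same holds with $b_n^\pm$ interchanged, $-\zeta_n$ Herglotz and $\zeta(\lambda)\in\mathbb C_-$.*

*Proof.* Pass to a subsequence that converges to the limit profile. Fix $x$ and put $a_n=(x_n+x,t_n)$. Then $G_n=G_n(\,\cdot\,;a_n)$ converges to the function $G_*$ of the limit profile at $x$. Set
$$d_-=g-g_{\eta_-},\qquad d_+=g_{\eta_+}-g.$$
Let $\Omega$ be a closed disk about $\lambda_0$ of sufficiently small radius $\rho$.

*Step 1: Changing the boundary conditions.* Prescribe slopes $\zeta_\pm\in\overline{\mathbb C_\pm}$ at the points $b_n^\pm$. In case (i) we take $\zeta_\pm=0$. In case (ii) we take $\zeta_+=\zeta_n$ and any constant $\zeta_-\in\mathbb C_-$. Let $\tilde Y_\pm=T_n(z;a_n,b_n^\pm)(1,\zeta_\pm)^\top$, with slopes $\tilde M_\pm$, and put
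$$\tilde G_n=\frac1{\tilde M_--\tilde M_+}=\frac{\tilde Y_{+,1}\,\tilde Y_{-,1}}{w_n},\qquad w_n=\det(\tilde Y_+,\tilde Y_-).$$

Let $z$ lie in a compact subset of the half-disk. By Lemma 2.2, $\zeta_+$ stays away from $M_-(z;b_n^+)$. So $(1,\zeta_+)$ is proportional to $(1,M_+)+\beta\,(1,M_-)$ with $\beta$ bounded. By (2.7), transport to $a_n$ multiplies $|\beta|$ by $e^{-2(d_++o(1))/\varepsilon_n}$. The same applies on the other side. Hence, for some $\kappa>0$ and all large $n$,
$$|\tilde G_n-G_n|\le e^{-\kappa/\varepsilon_n}\quad\text{on }\Omega\cap\{\operatorname{Im}z\ge\rho/32\},\tag{5.1}$$
and similarly on every compact subset of the half-disk.

*Step 2: A bound up to the real axis.* We show that
$$|\tilde G_n|\le e^{o(1)/\varepsilon_n}\quad\text{uniformly on }\Omega\cap\mathbb C_+,\tag{5.2}$$
and that $\tilde G_n$ is analytic on all of $\Omega$ in case (i). We use Hartogs' lemma [24, Theorem 4.1.9]. It says that a continuous upper bound for the limit in (4.4) also bounds the sequence, up to $o(1)$, on compact sets.

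Consider case (i). In the coordinates $(Y_1,zY_2)$, the transfer matrix of a constant $c$ over a unit interval at $z=\lambda_0$ is
$$\begin{pmatrix}\cosh k&k^{-1}\sinh k\\k\sinh k&\cosh k\end{pmatrix},\qquad k=\tfrac12\sqrt{1-4c\lambda_0}>0.$$
It maps the closed right half-plane of slopes, including $\infty$, into the open one. This is an open condition. By compactness, it therefore holds for all unit steps between $b_n^-$ and $b_n^+$, if $n$ is large and $z$ lies in a fixed neighborhood of $\Omega$. The slope zero at $b_n^-$ thus cannot arrive as the slope zero at $b_n^+$, and $w_n$ has no zeros in this neighborhood.

The harmonic functions $\varepsilon_n\log|w_n|$ are bounded above. Off the real axis they converge to $d_++d_-$, by the decomposition in Step 1. So they converge locally uniformly, and $d_++d_-$ is harmonic near $\Omega$. Both summands are subharmonic, hence harmonic. Hartogs' lemma gives $\varepsilon_n\log|\tilde Y_\pm|\le d_\pm+o(1)$, which proves (5.2).

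In case (ii), the slope $\zeta_+$ transported to $b_n^-$ lies in $\overline{\mathbb C_+}\cup\{\infty\}$ by (2.3), so it stays away from $\zeta_-$. Normalizing both solutions at $b_n^-$, we see that $\tilde G_n$ is analytic in $\mathbb C_+$ and that
$$|\tilde G_n|\le C\|T_n(z;a_n,b_n^-)\|^2\le e^{(C\operatorname{Im}z+o(1))/\varepsilon_n}\quad\text{on }\Omega\cap\mathbb C_+.$$
Since $\tilde G_n$ is bounded on compact subsets of the half-disk by Step 1, this gives (5.2).

*Step 3: Localization.* Let $q(z)=1-(z-\lambda_0)^2/\rho^2$ and $N=\lfloor\kappa/(2\varepsilon_n)\rfloor$, and set
$$\chi_n=\sum_{j>N/2}\binom Njq^j(1-q)^{N-j}.$$
On $\Omega\cap\mathbb R$ we have $0\le\chi_n\le1$. By the law of large numbers, $\chi_n\to1$ uniformly on $I=(\lambda_0-\rho/2,\lambda_0+\rho/2)$. On $\Omega$ we have $|\chi_n|\le3^N$, and also $|\chi_n|\le16|q|2^{-N}$ wherever $|q|\le1/16$. On $\partial\Omega$ we have $|q|=2|\operatorname{Im}z|/\rho$ and $|G_n|\le C/|\operatorname{Im}z|$. Hence (5.1) and (5.2) give
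$$\chi_n(\tilde G_n-G_n)\to0\quad\text{uniformly on }\partial\Omega\cap\mathbb C_+\text{ and on }\Omega\cap\{\operatorname{Im}z\ge\rho/32\}.\tag{5.3}$$

*Step 4: Proof of (i).* By symmetry, (5.3) also holds in $\mathbb C_-$. Let $\sigma_n$ be the measure of $G_n$. Since $\tilde G_n$ is analytic on $\Omega$ and $\chi_n$ vanishes at $\lambda_0\pm\rho$,
$$\int_{\Omega\cap\mathbb R}\chi_n\,d\sigma_n=\frac1{2\pi i}\oint_{\partial\Omega}\chi_n(\tilde G_n-G_n)\,dz\to0.$$
So the measure of $G_*$ vanishes on $I$, and $I$ does not depend on $x$.

*Step 5: Proof of (ii).* On $\Omega\cap\mathbb C_+$ consider
$$F_n=(1-\chi_n)G_n+\chi_n\tilde G_n.$$
For fixed $n$, the function $\operatorname{Im}F_n$ is bounded below, because $\tilde G_n$ and $(\chi_n(z)-\chi_n(\operatorname{Re}z))G_n(z)$ are bounded. For real $\lambda$ the transfer matrices are real, so $\operatorname{Im}\tilde G_n(\lambda+i0)\ge0$. Thus $\operatorname{Im}F_n\ge0$ almost everywhere on the diameter. On the arc, $\operatorname{Im}F_n\ge-o(1)$ by (5.3). Hence $\operatorname{Im}F_n\ge-o(1)$ throughout.

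Fix $\delta>0$. For large $n$, the functions $F_n+i\delta$ take values in $\mathbb C_+$. By (5.3) and Vitali's theorem, they converge to $G_*+i\delta$. Their arguments are bounded harmonic functions, so the boundary values of the arguments converge weak-$*$ in $L^\infty(I)$.

Fix $\theta\in(0,1)$ and let
$$B=\{\lambda\in I:|\zeta(\lambda)-\overline{\zeta_-}|<\theta\,|\zeta(\lambda)-\zeta_-|\}.$$
Real Möbius maps preserve the quotient of these two distances. For almost all $\lambda\in B$ and large $n$ we therefore have
$$|\operatorname{Re}(\tilde M_+-\tilde M_-)|\le\big|\tilde M_+-\overline{\tilde M_-}\big|\le\theta\,|\tilde M_+-\tilde M_-|.$$
This means that $\chi_n\tilde G_n$ lies in the convex cone $Q=\{w:\operatorname{Im}w\ge0,\ |\operatorname{Re}w|\le\theta|w|\}$.

By Kolmogorov's weak-type inequality, $(1-\chi_n)G_n\to0$ in measure on $I$. So $F_n+i\delta\in Q$ on $B$, outside sets whose measure tends to zero. Passing to the weak-$*$ limit of the arguments and then letting $\delta\downarrow0$, we obtain $G_*\in Q$ almost everywhere on $B$.

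Countably many choices of $\zeta_-$ give sets $B$ that cover almost all of $I$. As $\theta$ was arbitrary, $\operatorname{Re}G_*=0$ almost everywhere on $I$. The mirrored statement is proved by exchanging left and right. ∎

## 6. The zero dispersion limit

Let $v\in H^1_{\rm loc}(\mathbb R)$ be real, with $\sup_\xi\|v\|_{H^1(\xi,\xi+1)}<\infty$. For $0<\varepsilon\le1$, let $u^\varepsilon$ be a conservative solution of (1.4) with initial profile $v$. This means that $u^\varepsilon(\varepsilon x,\varepsilon t)$ is the first component of a conservative solution with initial data $v(\varepsilon x)$ and $\upsilon=0$. Put
$$g_\eta(z)=\frac12\operatorname{Re}\int_0^\eta\sqrt{1-4zv(\eta')}\,d\eta'.$$
With $J(\lambda)$ as in (4.5), we attach to each point $(\xi,\tau)$ the sets
$$S^\circ=\{\lambda:4\lambda v>1\text{ everywhere on }J(\lambda)\},\qquad S=\{\lambda:4\lambda v\ge1\text{ somewhere on }J(\lambda)\}.$$
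The first is open, the second is closed, and both depend only on $v$, $\xi$ and $\tau$.

**Theorem 6.1.** *The following statements hold as $\varepsilon\to0$.*

*(i) (Weak limit.) For every $(\xi,\tau)$, the problem (P1), (P2′), (P3) has a unique solution $g$. With $A_1$ as in (4.2), for every $\tau\in\mathbb R$,*
$$u^\varepsilon(\,\cdot\,,\tau)\to\partial_\xi A_1(\,\cdot\,,\tau)\quad\text{weak-}*\text{ in }L^\infty(\mathbb R).$$
*The rescaled energy measures converge vaguely to $\partial_\xi A_2\,d\xi$.*

*(ii) (Oscillations.) At every point $(\xi,\tau)$, every limit profile is reflectionless on $S^\circ$, and its spectrum lies between $S^\circ$ and $S$.*

*(iii) For every $\tau$ and all but countably many $\xi$, the set $S\setminus S^\circ$ has Lebesgue measure zero. At these points, every limit profile is reflectionless on its whole spectrum.*

*(iv) (Modulation.) The derivatives $\mathsf p=\partial_\xi g$ and $\mathsf q=\partial_\tau g$ exist for almost all $(\xi,\tau)$, and*
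$$\partial_\tau\mathsf p=\partial_\xi\mathsf q\tag{6.1}$$
*in distributions. Wherever they exist, they are harmonic in $\mathbb C\setminus(S\cup\{0\})$ and vanish on $S^\circ$. They satisfy $\mathsf p=\frac12+O(z)$ and $\mathsf q=-\operatorname{Re}\frac1{4z}+O(z)$ at zero, as well as $\mathsf p\ge0$, and $|\mathsf q|\le C\mathsf p$ for $|z|\ge1$.*

**Remark 6.2.** (a) Suppose that $S$ is a finite union of non-degenerate intervals and that $S\setminus S^\circ$ is null. The exponential representation then shows that $G^2$ is rational for every limit profile, so these profiles are finite-gap waves. The conditions in (iv) identify $\mathsf p$ and $\mathsf q$ as the real parts of the normalized Abelian integrals of $\mathbb C\setminus S$. Equation (6.1) is then Whitham's system in the form of Flaschka, Forest and McLaughlin [18]. If $S=E_c$, Example 2.4 gives $u^\varepsilon(\xi_\varepsilon,\tau_\varepsilon)\to c$ whenever $(\xi_\varepsilon,\tau_\varepsilon)\to(\xi,\tau)$.

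(b) Part (i) holds for every $v\in L^\infty(\mathbb R)$ if the initial profile is $v$ convolved with a mollifier of width $\varepsilon$. The first paragraph of the proof below applies at all Lebesgue points of $v$.

The proof of (iv) needs a stability property of the sets $O_\pm$.

**Lemma 6.3.** *If $\lambda\in O_\pm(g(\,\cdot\,;\xi,\tau)-g_\eta)$, then $\pm(g(\,\cdot\,;\xi',\tau')-g_\eta)>0$ in a fixed half-disk at $\lambda$ for all $(\xi',\tau')$ close to $(\xi,\tau)$.*

*Proof.* Consider the upper sign. By Lemma 4.2 (iv), it suffices to show that $\lambda\in O_+(f_\delta)$ for some $\delta>0$, where $f_\delta=g(\,\cdot\,;\xi-\delta,\tau)-g_\eta$. As $\delta\downarrow0$, these functions increase to $f_0$, locally uniformly on $\mathbb C\setminus\{0\}$.

Take a half-disk at $\lambda$ on which $f_0>0$, and an open interval $I$ in its diameter. Suppose that $I\cap O_+(f_\delta)=\emptyset$ for all $\delta>0$. By Lemma 3.2, all but finitely many points of $I$ then lie in $O_-(f_\delta)$. So $f_\delta$ is non-positive at these points and superharmonic across $I$. In the limit, $f_0$ is superharmonic and non-negative near $I$ and has zeros on $I$. This contradicts the minimum principle.

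Hence the diameter contains points $\lambda_1<\lambda<\lambda_2$ that lie in $O_+(f_\delta)$ for some $\delta$. By monotonicity and uniform convergence, $f_\delta>0$ on the whole semicircle joining them once $\delta$ is small. Now apply Lemma 3.2 (ii). ∎

*Proof of Theorem 6.1.* (i) Take any sequence $\varepsilon_n\to0$. The initial data lie in a fixed $\mathcal B_{K_0}$, and the only initial limit profile at $\eta$ is the constant $v(\eta)$. By Lemma 2.2,
$$\frac z{G_n(z;\eta/\varepsilon_n,0)}\to\sqrt{1-4zv(\eta)},$$
boundedly in $\eta$. So (4.1) holds, and Theorem 4.1 and Proposition 4.3 apply.

(ii) Let $\lambda_0\ne0$, and let $[\eta_-,\eta_+]$ be a small neighborhood of $J(\lambda_0)$. Then $g_{\eta_-}<g<g_{\eta_+}$ in a half-disk at $\lambda_0$. If $\lambda_0\notin S$, we have $4\lambda_0v<1$ on $[\eta_-,\eta_+]$, and Proposition 5.1 (i) applies.

If $\lambda_0\in S^\circ$, then $4\lambda v>1$ on $[\eta_-,\eta_+]$ for all $\lambda$ near $\lambda_0$. In particular, $g_{\eta_+}-g_{\eta_-}\le C\operatorname{Im}z$ near $\lambda_0$. In the variable $\eta=\varepsilon x$, system (2.1) at time zero reads
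$$\frac{dY}{d\eta}=\left[\frac1\varepsilon\begin{pmatrix}0&\lambda\\\frac1{4\lambda}-v&0\end{pmatrix}+\lambda\begin{pmatrix}v'&0\\-\varepsilon v'^2&-v'\end{pmatrix}\right]Y.$$
The first matrix has eigenvectors $(1,\pm m)^\top$ and imaginary eigenvalues $\pm\lambda m$, where
$$m(\eta)=\frac{i\sqrt{4\lambda v(\eta)-1}}{2|\lambda|}.$$

Pass to this basis and factor out $\exp(\pm\varepsilon^{-1}\lambda\int m)$. Up to $O(\varepsilon)$ in $L^1$, the new diagonal coefficients are fixed integrable functions. The off-diagonal ones are fixed integrable functions multiplied by $\exp(\pm2\varepsilon^{-1}\lambda\int m)$. They tend to zero weakly in $L^1$ by the Riemann–Lebesgue lemma. The fundamental matrix therefore converges uniformly to a diagonal one.

So the slope $m(\eta_+)$ at $b_n^+$ is carried to $m(\eta_-)+o(1)$ at $b_n^-$. Proposition 5.1 (ii) applies with $\zeta_n(z)=-\sqrt{1-4zv(\eta_+)}/(2z)$. Finally, the boundary values of $G$ are non-zero almost everywhere, so $S^\circ$ is contained in the spectrum.

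(iii) Fix $\tau$ and let $\xi<\xi'$. The difference $g(\,\cdot\,;\xi',\tau)-g(\,\cdot\,;\xi,\tau)$ is positive and harmonic in $\mathbb C_+$. So it cannot be $o(y)$ along any vertical line as $y\downarrow0$. By Proposition 4.3, this implies
$$\eta(\lambda;\xi)\ne\eta(\lambda;\xi')\quad\text{for almost all }\lambda.\tag{6.2}$$
Up to a countable set, $S\setminus S^\circ$ equals
$$N_\xi=\{\lambda:4\lambda\,v(\eta(\lambda;\xi))=1\}.$$

Let $\xi$ range over a bounded interval. Then $\eta(\lambda;\xi)$ stays in a fixed interval $[-L,L]$ for $\lambda\in N_\xi$, by Lemma 4.2 (iv). Let $\Lambda_k$ be the set of $\lambda\in[-k,k]$ for which $4\lambda v=1$ has at most $k$ solutions in $[-L,L]$. Since $v$ is absolutely continuous, Banach's indicatrix theorem shows that these sets exhaust $\mathbb R$ up to a null set. By (6.2), for any finitely many values of $\xi$,
$$\sum_\xi|N_\xi\cap\Lambda_k|\le k\,|\Lambda_k|\le2k^2.$$
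So $N_\xi$ has positive measure for at most countably many $\xi$.

(iv) By Lemma 4.2, the difference quotients of $g$ in $(\xi,\tau)$ are locally uniformly bounded on $\mathbb C\setminus\{0\}$. Rademacher's theorem, applied for countably many $z$, gives the existence of $\mathsf p$ and $\mathsf q$, and (6.1) follows. The normalizations and inequalities come from (P1) and Lemma 4.2.

Let $\lambda_0$ and $\eta_\pm$ be as in the proof of (ii). By Lemma 6.3,
$$g_{\eta_-}<g(\,\cdot\,;\xi',\tau')<g_{\eta_+}$$
in a fixed half-disk at $\lambda_0$, for all $(\xi',\tau')$ near $(\xi,\tau)$. If $\lambda_0\in S^\circ$, the outer functions agree on the diameter, so all difference quotients vanish there. If $\lambda_0\notin S$, then $g_{\eta_+}-g_{\eta_-}$ is harmonic near $\lambda_0$. Its two subharmonic summands $g_{\eta_+}-g$ and $g-g_{\eta_-}$ are then harmonic, and so are the difference quotients. Both properties pass to the limit, since the quotients are uniformly bounded. ∎

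## 7. Long-time asymptotics

### 7.1. General tails

We now apply Theorem 4.1 to a single solution, with $\varepsilon_n=1/|t_n|$.

**Corollary 7.1.** *Suppose that the initial data of a conservative solution have Lyapunov exponents*
$$\gamma^\pm(z)=\lim_{x\to\pm\infty}\frac1{|x|}\log\|T(z;(x,0),o)\|,\qquad z\in\mathbb C_+.$$
*Then the functions $\xi\mapsto u(\xi|t|,t)$ converge weak-$*$ in $L^\infty(\mathbb R)$, both as $t\to\infty$ and as $t\to-\infty$. The two limits depend only on $\gamma^+$ and $\gamma^-$.*

*Proof.* By (2.7) and (2.8), condition (4.1) holds with $g_\eta=\eta\gamma^\pm$ for $\pm\eta\ge0$. ∎

By (2.8), the exponents are spatial means of a continuous function on $\mathcal B_K$. They therefore exist for asymptotically periodic or almost periodic tails, such as that of the Jacobi peakons in [10, Section 7]. By the ergodic theorem, they also exist almost surely for bounded stationary random tails.

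### 7.2. Steps of finite energy

Consider a conservative solution whose initial data satisfy
$$u_0-c_-\in H^1(-\infty,0],\qquad u_0-c_+\in H^1[0,\infty),\qquad\upsilon_0(\mathbb R)<\infty,\tag{7.1}$$
and write $E_\pm=E_{c_\pm}$. Then $g_\eta=\eta\gamma_{c_\pm}$ for $\pm\eta\ge0$, so Proposition 4.3 applies with a step function $v$. For $(\xi,\tau)\ne(0,0)$ and $g=g(\,\cdot\,;\xi,\tau)$, put
$$\Sigma(\xi,\tau)=\big(E_+\cap O_+(g)\big)\cup\big(E_-\cap O_-(g)\big).$$
By Lemma 3.2, this is a finite union of intervals. It depends only on $c_\pm$, $\xi$ and $\tau$.

We need one spectral result [15, Theorem 1.1]: *if $u-1\in H^1(\mathbb R)$ and $\upsilon$ is finite, then the essential spectrum of (1.3) is $[\frac14,\infty)$, and the absolutely continuous spectrum has multiplicity two and is essentially supported on this interval.* We apply it to a rescaled extension of each half of the data. It shows that $M_\pm(\,\cdot\,;o)$ is meromorphic off $E_\pm$ and has non-real boundary values almost everywhere on $E_\pm$. If $c_\pm=0$, then $E_\pm$ is empty and meromorphy follows from discreteness of the spectrum [16, Proposition 3.10].

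**Theorem 7.2.** *Assume (7.1).*

*(i) Let $t_n\to\pm\infty$ and $x_n/|t_n|\to\xi$. Then every limit point of the translates $(u(\,\cdot+x_n,t_n),\mu(\,\cdot+x_n,t_n))$ is reflectionless on $\Sigma(\xi,\pm1)$. Its spectrum consists of this set and at most four further points.*

*(ii) (Rarefaction.) Let $c_-<c_+$ and put*
$$c(\xi)=\min\{\max\{\xi/3,\,c_-\},\,c_+\}.$$
*Let $V$ be the countable set of all $\xi$ such that $\xi-c(\xi)=\frac1{2\lambda}$ for an eigenvalue $\lambda\notin E_+\cup E_-$ of the initial data. Then, for every closed set $F\subseteq\mathbb R$ disjoint from $V$,*
$$\lim_{t\to\infty}\ \sup_{x/t\in F}\big|u(x,t)-c(x/t)\big|=0.$$

*(iii) (Dispersive shock.) Let $c_->c_+\ge0$. Then, up to finitely many points, $\Sigma(\xi,1)$ is obtained from $E_-$ by removing one interval, which may be empty. In particular, it has at most one gap.*

*Proof.* (i) The argument works for any $(\xi,\tau)\neq(0,0)$. Let $\lambda_0\in O_+(g)$. For large $L$ we have $g_0=0<g<g_L$ in a half-disk at $\lambda_0$.

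If $\lambda_0$ is an interior point of $E_+$, apply Proposition 5.1 (ii) with $\eta_-=0$, $\eta_+=L$ and $\zeta_n=M_+(\,\cdot\,;b_n^+)$. The transported slope is $M_+(\lambda+i0;o)$, which lies in $\mathbb C_+$ and does not depend on $n$.

If $\lambda_0\notin E_+$, then $g$ and $g_L-g$ are subharmonic near $\lambda_0$ and have a harmonic sum. So $g$ is harmonic and positive near $\lambda_0$. Hence $g>g_{\eta_-}$ there for some $\eta_->0$, and Proposition 5.1 (i) applies.

Points of $O_-(g)$ are treated in the same way, and at most four points are exceptional.

(ii) By compactness, it suffices to identify the limit profiles when $t_n\to\infty$ and $x_n/t_n$ tends to a point of $F$ or to $\pm\infty$. In the latter case take $\varepsilon_n=1/|x_n|$. Then $(\xi,\tau)=(\pm1,0)$ and $g=\pm\gamma_{c_\pm}$. There are no exceptional points and $\Sigma=E_\pm$, so the limit is the constant $c_\pm$ by Example 2.4.

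Now let $x_n/t_n\to\xi\in F$ and $c=c(\xi)$. By the symmetry $u(x,t)\mapsto-u(-x,t)$ we may assume that $c\ge0$, so that $E_c\subseteq E_+$. We claim that
$$g(z;\xi,1)=\frac12\operatorname{Re}\Big[\Big(\xi-c-\frac1{2z}\Big)\sqrt{1-4cz}\Big].\tag{7.2}$$
Let $g$ denote the right-hand side for the moment. Property (P1) is clear.

For a step, $\Gamma_\lambda$ consists of two coordinate half-axes. So (P2′) requires that, almost everywhere, $g\,\partial_yg=0$ and
$$\pm g\le0\ \text{ on }E_\pm,\qquad\pm\partial_yg\le0\ \text{ off }E_\pm.$$
Write $k=1/(2\lambda)$. Off $E_c$ we have $\partial_yg=0$, and $g$ has the sign of $\xi-c-k$.

- If $\lambda\in E_+\setminus E_c$, then $c<c_+$. Hence $\xi\le3c$ and $k>2c$, so $g(\lambda)<0$.
- If $\lambda\in E_-\setminus E_c$, then $c_-<0$. Hence $\xi\ge3c$ and $k<0$, so $g(\lambda)>0$.

On $E_c$ we have $g=0$, $0<k\le2c$ and
$$\partial_yg=\frac{c(\xi-3c)+(2c-k)(c+k)}{\sqrt{4c\lambda-1}}.$$
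If $\xi\ge3c$, this is positive in the interior of $E_c$. If $\xi<3c$, then $E_c=E_-\subseteq E_+$ and no sign is required. This proves (P2′), and so (P2) holds by the last part of the proof of Proposition 4.3.

At infinity, $g=(\xi-c)\gamma_c+O(1)$ and $\gamma_c\le\gamma_{c_+}+O(1)$. Moreover, $\xi<c$ forces $c=c_-$. So for large $L$ the subharmonic functions $(g-g_L)^+$ and $(g-g_{-L})^-$ are bounded at infinity. They also vanish on any given small circle about zero if $L$ is large. The maximum principle gives (P3), and (7.2) follows.

The signs found above show that $\Sigma(\xi,1)$ is $E_c$ with at most finitely many points removed. The only possible exceptional point outside $E_c$ is the zero $\lambda_0$ of $g$ given by $1/(2\lambda_0)=\xi-c$. If it lies outside $E_c$, then it lies outside $E_+\cup E_-$, and it is not an eigenvalue because $\xi\notin V$. The two Weyl solutions of the initial data can then be chosen analytic and linearly independent in a disk about $\lambda_0$. As in the proof of Proposition 2.5, all functions $G(\,\cdot\,;a)$ are analytic in this disk.

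So the limit profile has spectrum $E_c$ and is reflectionless there. By Example 2.4, it is the constant $c$.

(iii) By (P1), small positive $\lambda$ belong to $O_-(g)$. Since $(0,\infty)$ contains at most two exceptional points, $O_+(g)\cap(0,\infty)$ is an interval with at most one point removed. As $E_+\subseteq E_-$, the set $E_-\setminus\Sigma$ agrees with $(E_-\setminus E_+)\cap O_+(g)$ up to finitely many points. ∎

The data in the question of [10] have $c_-=0<c_+$. Part (ii) describes them as $t\to\infty$. The symmetry $(x,t)\mapsto(-x,-t)$ interchanges $c_-$ and $c_+$, so part (iii) applies to them as $t\to-\infty$.

**Corollary 7.3.** *Let $u$ be a Laguerre infinite-peakon solution from [10, Section 6], with spectral measure supported on $[\alpha,\infty)$. Then*
$$\lim_{t\to\infty}\ \sup_{x\in\mathbb R}\Big|u(x,t)-\min\Big\{\frac{x^+}{3t},\frac1{4\alpha}\Big\}\Big|=0.$$

*Proof.* By [10, Section 6.1], condition (7.1) holds with $c_-=0$ and $c_+=1/(4\alpha)$. There are no eigenvalues, so we may take $F=\mathbb R$ in Theorem 7.2 (ii). ∎

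## Appendix A. Lagrangian coordinates for weak solutions

The construction below uses the energy variable of Bressan, Chen and Zhang [7]. We include it because Definition 2.1 assumes less than [7] does.

**Lemma A.1.** *Let $(u,\mu)$ be a conservative solution. For almost every $t$, the measure $\mu(\,\cdot\,,t)$ has no atoms. There are locally Lipschitz functions $X,U,H$ of $(s,t)\in\mathbb R^2$ with the following properties. For every $t$, the functions $X$ and $H$ are non-decreasing in $s$, the function $X$ maps onto $\mathbb R$, one has $U=u(X,t)$, and $\mu(\,\cdot\,,t)$ is the image of $H_s\,ds$ under $X$. Almost everywhere,*
$$X_t=U,\qquad U_t=-P_x(X,t),\qquad H_t=U^3-2U\,P(X,t).\tag{A.1}$$

*Proof.* Put $m=dx+\mu$ and $j=u+u^3-2Pu$. Then $m_t+(um-j)_x=0$. So there is a function $F\in BV_{\rm loc}(\mathbb R^2)$, continuous in $t$ with values in $L^1_{\rm loc}$, such that
$$F_x=m,\qquad F_t=j-um.$$
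Let $\hat X(\beta,t)$ be the generalized inverse of $x\mapsto F(x,t)$, and set $\hat U=u(\hat X,t)$ and $\hat\jmath=j(\hat X,t)$. These functions are continuous. They are Lipschitz in $\beta$, locally uniformly in $t$, because $dx\le m$, $|u_x|dx\le m$ and $|P_x|\le P$.

Let $\varphi\in C_c^\infty(\mathbb R)$, and let $\Theta$ be the composition of a primitive of $\varphi$ with $F$. Then $\Theta_x$ is the image of $\varphi\,d\beta$ under $\hat X$. The chain rule for $BV$ functions gives $\Theta_t+u\Theta_x=j\,\varphi(F)$. Hence, for every $C^1$ function $k(x,t)$,
$$\frac d{dt}\int k\,\Theta_x=\int(k_t+uk_x)\,\Theta_x-\int k_x\,j\,\varphi(F)\,dx.\tag{A.2}$$
The choice $k=x$ gives $\hat X_t+\hat\jmath\hat X_\beta=\hat U$.

Next take $k=u*\vartheta_\delta$, where $\vartheta_\delta$ is a spatial mollifier of width $\delta$. By (1.2) and the Cauchy–Schwarz inequality,
$$|k_t+uk_x+P_x*\vartheta_\delta|\le C\int_{x-\delta}^{x+\delta}u_x^2\,dx',$$
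and the right-hand side tends to zero boundedly. If $\vartheta_\delta$ is supported on one side of zero, then $P_x*\vartheta_\delta$ tends to a one-sided limit of $P_x$. So (A.2) gives
$$\hat U_t+\hat\jmath\hat U_\beta=-P_x(\hat X\pm0,t)$$
for both signs. The jump of $P_x$ at $x$ is $-\frac12\mu(\{x\},t)$, so there are no atoms for almost every $t$.

The two transport equations show that $\hat X$ and $\hat U$ are locally Lipschitz in both variables. Let $\beta(s,t)$ solve $\beta_t=\hat\jmath(\beta,t)$ with $\beta(s,0)=s$. The map $(s,t)\mapsto(\beta,t)$ is a locally bi-Lipschitz homeomorphism of $\mathbb R^2$. The functions $X=\hat X(\beta,t)$, $U=\hat U(\beta,t)$ and $H=\beta-X$ have all the stated properties. ∎
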